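\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\rt}{\operatorname{rt}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Ht}{\operatorname{ht}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title{Uniform bounds on the prime spectrum\\ and a question of Sally}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We answer a question that Sally left open in 1978.

\begin{mainthm}\label{A}
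Let $A$ be a noetherian local ring. There is a uniform bound on the number of generators of the prime ideals of $A$ if and only if $\dim A\leq 2$.
\end{mainthm}

The bound in dimension two is Sally's, and she asked whether it characterizes that dimension \cite[Chapter 3]{sally}. Primes with many generators have long been known in polynomial rings (Macaulay \cite{mac}) and in power series rings in three variables (Moh \cite{moh}). For a general local ring it was not even known whether $\dim A\geq 3$ forces some nonmaximal prime to fail to be a complete intersection. That it does is a conjecture of Shimoda. Goto, O'Carroll and Planas-Vilanova proved it for regular rings, for certain rings of multiplicity at most three and in a graded setting \cite{gop1,gop2}. Theorem~\ref{A} proves it in general.

The question belongs to a family of problems on uniform bounds. By a theorem of Cohen and Sally \cite{cohen,sally}, the number of generators $\mu(I)$ is bounded on \emph{all} ideals of a noetherian local ring exactly when the dimension is at most one. Planas-Vilanova \cite{pv} found the same threshold for the relation type $\rt(I)$ over excellent rings, and applied it to the Artin-Rees lemma. Given finitely generated modules $N\subseteq M$ and a set of ideals $\mathcal W$, let $s(N,M;\mathcal W)$ be the least $s\geq 1$, possibly infinite, such that
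\[
I^{n}M\cap N=I^{n-s}(I^{s}M\cap N)\qquad\text{for all } n\geq s \text{ and all } I\in\mathcal W .
\]
If it is finite, the pair has the \emph{strong uniform Artin-Rees property} on $\mathcal W$. The main theorem of \cite{pv} gives this property on the set of all ideals when the ring is excellent and $\dim M/N\leq 1$.

In higher dimension the weaker inclusion $I^nM\cap N\subseteq I^{n-s}N$ still holds uniformly. Huneke \cite{huneke} proved this for large classes of rings, and Ma, McDonald, R.G. and Schwede \cite{mmrs} for all quasi-excellent rings of finite dimension. The strong property, however, fails \cite{wang}, and $\mathcal W$ has to be restricted. It holds on the principal ideals \cite{oc}. It also holds on the maximal ideals of an excellent ring, as Duncan and O'Carroll \cite{do} showed in response to Eisenbud and Hochster \cite{eh}. On the whole prime spectrum, O'Carroll and Planas-Vilanova \cite{op} gave a counterexample built from affine space curves.

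We show that the failure on the prime spectrum occurs in every noetherian ring of dimension at least three, and for the three invariants at once.

\begin{mainthm}\label{B}
Let $A$ be a noetherian ring and let $h$ be an integer with $2\leq h<\dim A$. There is an element $x\in A$ such that, for every integer $r$, some prime ideal $P$ of height $h$ satisfies
\[
\mu(P)>r,\qquad \rt(P)>r,\qquad s(xA,A;\{P\})>r .
\]
\end{mainthm}

We also prove that no such failure occurs in an excellent ring of dimension two. This gives the analogue for prime ideals of \cite[Theorem 3]{pv}, with the threshold raised by one.

\begin{mainthm}\label{C}
For an excellent ring $A$ the following are equivalent:
\begin{itemize}
\item[$(i)$] $\rt(P;M)$ is bounded on $\Spec A$ for each finitely generated module $M$.
\item[$(ii)$] $\rt(P)$ is bounded on $\Spec A$.
\item[$(iii)$] $s(N,M;\Spec A)<\infty$ for all finitely generated modules $N\subseteq M$.
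\item[$(iv)$] $\mu(P)$ is bounded on $\Spec A$.
\item[$(v)$] $\dim A\leq 2$.
\end{itemize}
\end{mainthm}

The difficulty in Theorem~\ref{B} is that a prime of $A$ may have several analytic branches, which we cannot prescribe. Our argument controls one branch only. We map $A$ to a regular local ring $S$ with parameters $\alpha,\beta,t$, and take a curve very close to the axis $\alpha=\beta=0$. Transversally to the axis, the curve is a shrunken copy of a general set of points in the plane, all conjugate over the field of the axis. Its contraction to $A$ defines the curve up to a power of $t$, and that power does not grow as the set of points shrinks. This suffices to carry the invariants of the points back to $A$. The use of general points goes back to Macaulay, and the use of monomials without relations of small degree is suggested by Wang's example.

Section~\ref{prel} collects some elementary facts, and Section~\ref{three} proves Theorem~\ref{B}. In Section~\ref{growth} we bound the relation type of ideals whose powers need linearly many generators. Section~\ref{two} applies this to primes in dimension two, and Section~\ref{final} completes the proofs of Theorems~\ref{A} and~\ref{C}. All rings are commutative and noetherian.

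\section{Preliminaries}\label{prel}

Let $I=(f_1,\ldots,f_e)$ be an ideal of $A$, let $M$ be a finitely generated module, and let $\mathcal R(I;M)=\bigoplus_n I^nM$. The \emph{relation type} $\rt(I;M)$ is the least $r\geq1$ such that the kernel of $M[T_1,\ldots,T_e]\to\mathcal R(I;M)$ is generated in degrees at most $r$. We put $\rt(I)=\rt(I;A)$. By \cite[Section 2]{pv}, the relation type does not depend on the generators, it is the supremum of its values at the maximal ideals, it is unchanged by faithfully flat extension, and it can be computed from $\gr_I(M)$. By \cite[Theorem 2]{pv},
\begin{equation}\label{srt}
s(N,M;\mathcal W)\leq\sup\{\rt(I;M/N)\mid I\in\mathcal W\}.
\end{equation}
A graded module is generated in degrees at most its Castelnuovo-Mumford regularity \cite[15.3.1]{bs}. Hence
\begin{equation}\label{reg}
\rt(I;M)\leq\operatorname{reg}\mathcal R(I;M)+1 .
\end{equation}

\begin{lemma}\label{tors}
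Let $V$ be a discrete valuation ring with uniformizer $t$ and fraction field $K$. Let $F''\to F\to F'$ be a complex of finite free $V$-modules that becomes exact over $K$. Then one power of $t$ kills the homology of its reduction modulo $t^b$ for all $b\geq1$.
\end{lemma}

\begin{proof}
By the universal coefficient theorem, that homology is an extension of a submodule of the torsion of $\operatorname{coker}(F\to F')$ by a quotient of the homology over $V$. Both of these have finite length.
\end{proof}

For a module $W$ over a local ring, let $\omega(W)$ be the supremum of the numbers of generators of its submodules. If $W'\subseteq W$, then $\omega(W')$ and $\omega(W/W')$ are at most $\omega(W)$, and $\omega(W)\leq\omega(W')+\omega(W/W')$.

\begin{lemma}\label{omega}
Let $W$ be a finitely generated $A$-module.
\begin{itemize}
\item[$(1)$] If $(A,\fm)$ is local and $y\in\fm$, then $\omega(W)\leq\ell(W/yW)$.
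\item[$(2)$] If $A$ is excellent, then $\omega(W_\fm)$ is bounded on the set of maximal ideals $\fm$ with $\dim W_\fm\leq1$.
\end{itemize}
\end{lemma}

\begin{proof}
In $(1)$ we may assume that the length is finite. For $W'\subseteq W$,
\[
\ell(W'/yW')=e(y;W')+\ell(0:_{W'}y)\leq e(y;W)+\ell(0:_Wy)=\ell(W/yW).
\]
For $(2)$, a prime filtration reduces us to $W=A/\fq$. The singular locus of this domain is closed and proper, so it contains only finitely many primes of height one. Apply $(1)$ at those. At the other points under consideration, $W_\fm$ is zero, a field or a discrete valuation ring.
\end{proof}

\section{Proof of Theorem 2}\label{three}

We first map $A$ to a regular ring whose parameters are fractions from $A$.

\begin{lemma}\label{chart}
Let $\fq\subset\fp$ be primes of $A$ with $\dim(A/\fq)_\fp=3$. There are a regular local ring $S$ with regular system of parameters $\alpha,\beta,t$, a homomorphism $\varphi:A\to S$ that factors through a local homomorphism $(A/\fq)_\fp\to S$, and elements $u,x,y,z\in A$ such that
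\[
\varphi(u)S=t^aS\ \text{ for some } a\geq1,\qquad \varphi(x)=\varphi(u)\alpha,\quad \varphi(y)=\varphi(u)\beta,\quad \varphi(z)=\varphi(u)t .
\]
\end{lemma}

\begin{proof}
We may multiply $u,x,y,z$ by a common element outside $\fp$. So we may assume that $A$ is a local domain of dimension three, with residue field $k$. Let $(T,\fm_T)$ be a three-dimensional domain that is a quotient of $\widehat A$.

The normalized blow-up of $\fm_T$ is of finite type over $T$. Let $E$ be a reduced irreducible component of its closed fibre. Then $E$ has codimension one, and it has dimension two over $k$ by the dimension formula. Choose an affine open set $\Spec B$ meeting $E$ such that $E$ is defined in $B$ by one element $t_0$ and $B/t_0B$ is regular. Write $B=T[b_1,\ldots,b_q]$ with $b_1=t_0$ and $b_i=c_i/u_0$, where $c_i\in T$ and $0\neq u_0\in\fm_T$.

Let $\fn$ be a closed point of $E\cap\Spec B$ that lies on no other component of the zero set of $u_0$. Then $S=B_\fn$ is regular of dimension three, $\fm_T\subseteq t_0S$, and $u_0S=t_0^aS$ for some $a\geq 1$.

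Choose $c_i',u_1\in A$ congruent to $c_i,u_0$ modulo $\fm_T^{a+2}$. The element $b_i'=\varphi(c_i')/\varphi(u_1)$ lies in $S$ and is congruent to $b_i$ modulo $t_0^2$. In particular $t=b_1'$ generates $t_0S$. The maximal ideal of $S/tS$ is generated by two polynomials in the $b_i$ with coefficients in $k$. Lift the coefficients to $A$ and evaluate at the $b_i'$ to obtain $\alpha$ and $\beta$. A large power $u$ of $u_1$ multiplies $\alpha,\beta,t$ into $\varphi(A)$.
\end{proof}

Next we construct the points. Let $V$ be a discrete valuation ring with uniformizer $t$ and fraction field $K$. We regard $V$ as an algebra over the polynomial ring $\Lambda=\mathbb Z[t]$. The image of $\Lambda$ in $V$ is a domain and not a field. So it is infinite, and the kernel of $\Lambda\to V$ is a principal prime ideal.

\begin{lemma}\label{points}
Let $r\geq4$. There are integers $m>r$, $n\geq1$ and $D\geq1$, elements $\xi,\eta$ of $\Lambda'=\Lambda[\tau]/(\tau^D-t)$, and forms $G_1,\ldots,G_m\in\Lambda[X,Y,W]$ of degree $n$ with $G_i(\xi,\eta,1)=0$, having the following properties.
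\begin{itemize}
\item[$(a)$] Evaluation at $(\xi,\eta,1)$, as a map $K[X,Y,W]_i\to K\otimes_\Lambda\Lambda'$, is injective for $i<n$. For $i=n$ its kernel has basis $G_1,\ldots,G_m$.
\item[$(b)$] The forms $G_i(0,Y,W)$ satisfy no nonzero homogeneous relation of degree at most $r$ over $K$.
\item[$(c)$] There is a form $H\in\Lambda[T_1,\ldots,T_m]$, nonzero over $K$, with $H(G)=0$ in $\Lambda[X,Y,W]$.
\item[$(d)$] There is a form $H'\in\Lambda[T_1,\ldots,T_m]$ of some degree $j>r$ such that $H'(G)$ is divisible by $X$ in $\Lambda[X,Y,W]$ and is nonzero over $K$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $n=(r+1)^{r+2}$. Choose $m\in\{r+1,r+2\}$ so that $D=\binom{n+2}{2}-m$ is invertible in $K$, and choose $j>r$ with $\binom{j+2}{2}>jn+1$. Consider the following conditions on a $D$-tuple of points of $\mathbb P^2(\overline K)$, where $U$ denotes the space of forms of degree $n$ that vanish on it.
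\begin{itemize}
\item[$(1)$] No nonzero form of degree $n-1$ vanishes on the points, and $\dim U=m$.
\item[$(2)$] The map $\operatorname{Sym}^iU\to\overline K[Y,W]$ given by $X=0$ is injective for $i\leq r$.
\item[$(3)$] $\dim U^j>jn+1$.
\end{itemize}
These are conditions of large rank, so together they define an open set of $D$-tuples. We show that it is not empty.

Put $e_l=(r+1)^l$ for $1\leq l\leq m$. Let $\Sigma$ be the set of pairs $(i,i')$ of nonnegative integers with $i+i'\leq n$, with the $m$ pairs $(e_l,n-e_l)$ removed. Choose distinct $a_0,\ldots,a_n\in\overline K$ and take the points $(1:a_i:a_{i'})$ for $(i,i')\in\Sigma$. In the chart $X=1$, put $p_i(Y)=\prod_{l<i}(Y-a_l)$. The products $p_i(Y)p_{i'}(W)$ with $i+i'\leq n$ form a basis of the polynomials of degree at most $n$. By triangularity, those indexed by $\Sigma$ restrict to a basis of the functions on the points. The remaining ones, $F_l=p_{e_l}(Y)p_{n-e_l}(W)$, vanish on the points. This gives $(1)$.

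The homogenization of $F_l$ restricts to $Y^{e_l}W^{n-e_l}$ on the line $X=0$. Uniqueness of expansions in base $r+1$ gives $(2)$. On the line $Y=a_{e_1}$, the function $F_2/F_1$ vanishes identically and $F_3/F_2$ is not constant. These two functions are therefore algebraically independent. Hence $\dim U^j\geq\binom{j+2}{2}$, which gives $(3)$.

Now write $\xi=\sum_{i<D}\xi_i\tau^i$ and $\eta=\sum_{i<D}\eta_i\tau^i$. The polynomial $\tau^D-t$ has $D$ distinct roots in $\overline K$, and substituting them in $(\xi:\eta:1)$ gives a $D$-tuple of points. Its affine coordinates are obtained from the $\xi_i,\eta_i$ by an invertible linear map. Since $\Lambda$ has infinite image in $K$, we can choose $\xi_i,\eta_i\in\Lambda$ so that $(1)$, $(2)$ and $(3)$ hold. The evaluation map $\Lambda[X,Y,W]_n\to\Lambda'\cong\Lambda^D$ then has a $D\times D$ minor that is nonzero in $K$. Cramer's rule gives elements $G_1,\ldots,G_m$ of its kernel that form a basis of the kernel over $K$. This proves $(a)$ and $(b)$.

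As $m>3$, the $G_i$ satisfy a nonzero homogeneous relation $H$ over $\Lambda$. Divide it by the greatest common divisor of its coefficients. Since the kernel of $\Lambda\to K$ is principal, $H$ is then nonzero over $K$. This proves $(c)$.

By $(3)$ there are $jn+2$ monomials of degree $j$ in the $G_i$ that are linearly independent over $K$. Their restrictions to $X=0$ lie in a free $\Lambda$-module of rank $jn+1$. A linear relation among these restrictions with coprime coefficients gives $(d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Choose a prime $\fp$ of height $h+1$ and a chain of primes of length $h+1$ ending in $\fp$. Let $\fq$ be its member of height $h-2$. Then $\dim(A/\fq)_\fp=3$, and Lemma~\ref{chart} provides $\varphi:A\to S$ and $u,x,y,z$. We show that this $x$ has the required property.

Fix $r\geq4$ and apply Lemma~\ref{points} to $V=S/(\alpha,\beta)$. The prime $P$ will depend on one further integer $\nu\geq1$, which will be taken large at the end. \emph{The constants $b,b',c_0,c,c'$ below do not depend on $\nu$.}

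\medskip\noindent\emph{Step 1: the prime.}
Put $w=\varphi(u)^\nu$. The ring $S'=S[\tau]/(\tau^D-t)$ is regular local with parameters $\alpha,\beta,\tau$. Since $w\in\tau S'$, the quotient
\[
V'=S'/(\alpha-w\xi,\ \beta-w\eta)
\]
is a discrete valuation ring with uniformizer $\tau$. Let $Q$ be the kernel of $S\to V'$ and put $P=\varphi^{-1}(Q)$. Then $Q$ is a prime of height two, and $u\notin P$.

Treating $x,y,z,u$ for a moment as indeterminates, substitute
\[
X=x/u,\qquad Y=y/u,\qquad t=z/u,\qquad W=u^\nu
\]
in a form $F\in\Lambda[X,Y,W]$. For some $b$ independent of $\nu$, the product $u^bF$ lies in $\mathbb Z[x,y,z,u]$ and so defines an element of $A$. Its image in $S$ is $\varphi(u)^bF(\alpha,\beta,w)$. If $F(\xi,\eta,1)=0$, this element belongs to $P$. In particular, for a common $b$, we obtain elements $g_i=u^bG_i$ of $P$.

The same applies to the norm forms $\det(X-W\xi)$ and $\det(Y-W\eta)$ of $\Lambda'$ over $\Lambda$. Their values in $S$ are congruent to $\alpha^D$ and $\beta^D$ modulo $t$. So $Q$ is minimal over $\varphi(P)S$, and
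\[
2=\dim S_Q\leq\dim(A/\fq)_P .
\]
Thus $\Ht P\geq h$. As $P\subsetneq\fp$, we have $\Ht P=h$.

\medskip\noindent\emph{Step 2: leading forms.}
Put $\fa=(\alpha,\beta,w)$ and $\overline V=S/\fa=V/t^{a\nu}V$. The generators of $\fa$ form a regular sequence, so $\gr_\fa(S)=\overline V[X,Y,W]$.

Let $f\in Q\cap\fa^i$ and write $f=F(\alpha,\beta,w)$, with $F$ a form of degree $i$ over $S$. In the domain $V'$ we have $w^iF(\xi,\eta,1)=0$, and hence $F(\xi,\eta,1)=0$. Moreover $V'/wV'=\overline V\otimes_\Lambda\Lambda'$. So the class of $f$ in $\fa^i/\fa^{i+1}$ lies in the kernel of evaluation at $(\xi,\eta,1)$ over $\overline V$.

By $(a)$ and Lemma~\ref{tors}, there is $c_0$ such that $t^{c_0}$ kills this kernel when $i<n$, and multiplies it into the span of the $G_l$ when $i=n$. Put $c=(n+1)c_0$. By induction on $i$ we get $t^cQ\subseteq\fa^n$, and the image of $t^cQ$ in $\fa^n/\fa^{n+1}$ lies in the span of the $G_l$. We therefore have a ring homomorphism
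\[
\theta:\mathcal R(P;A)\longrightarrow\overline V[X,Y,W],\qquad
\theta(f)=t^{ci}\varphi(f)\bmod\fa^{in+1}\quad(f\in P^i).
\]
It sends $P^i$ into the forms of degree $i$ in $G_1,\ldots,G_m$. Also $\theta(g_l)=\varepsilon G_l$, where $\varepsilon=t^c\varphi(u)^b$ is a nonzero element of $V$ that does not depend on $\nu$.

By $(b)$ and Lemma~\ref{tors}, there is $c'$ such that
\begin{equation}\label{low}
F\in\overline V[T_1,\ldots,T_m]_i,\quad i\leq r,\quad F(G)|_{X=0}=0\quad\Longrightarrow\quad t^{c'}F=0 .
\end{equation}

\medskip\noindent\emph{Step 3: generators.}
The $\varepsilon G_l$ are linearly independent over $K$. By the elementary divisor theorem, their span over $\overline V$ needs $m$ generators when $\nu$ is large. This span lies in the $\overline V$-module spanned by $\theta(P)$, which is generated by $\mu(P)$ elements. Over a quotient of a discrete valuation ring, a submodule needs no more generators than the module. Hence $\mu(P)\geq m>r$.

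\medskip\noindent\emph{Step 4: relation type.}
Extend $g_1,\ldots,g_m$ to a system of generators $g_1,\ldots,g_e$ of $P$. Choose linear forms $L_l\in\overline V[T_1,\ldots,T_m]$ with $\theta(g_l)=L_l(G)$, taking $L_l=\varepsilon T_l$ for $l\leq m$. Let $\psi:A[T_1,\ldots,T_e]\to\overline V[T_1,\ldots,T_m]$ be the homomorphism with $T_l\mapsto L_l$.

If $F$ is a homogeneous relation on the $g_l$ of degree at most $r$, then $\psi(F)(G)=0$, and so $t^{c'}\psi(F)=0$ by \eqref{low}. If $\rt(P)\leq r$, the equality $t^{c'}\psi(F)=0$ therefore holds for every relation $F$.

Choose $b'$ so that $u^{b'}H$ and $u^{b'}H'$, with $t=z/u$, have coefficients in $\mathbb Z[z,u]$. By $(c)$, the identity $(u^{b'}H)(g_1,\ldots,g_m)=0$ holds in $\mathbb Z[x,y,z,u]$, and hence in $A$. But
\[
t^{c'}\psi(u^{b'}H)=t^{c'}\varphi(u)^{b'}\varepsilon^{\deg H}H .
\]
This is the reduction of a fixed nonzero polynomial over $V$, so it is nonzero for large $\nu$. Thus $\rt(P)>r$.

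\medskip\noindent\emph{Step 5: the Artin-Rees number.}
Let $f\in P^r\cap xA$. Then $\varphi(f)\in\alpha S$, and since $\gr_\fa(S)/(X)=\gr_\fa(S/\alpha S)$, the form $\theta(f)$ is divisible by $X$. It is also a form of degree $r$ in the $G_l$. By \eqref{low}, $t^{c'}\theta(f)=0$. If $s(xA,A;\{P\})\leq r$, it follows that $t^{c'}$ kills $\theta(f)$ for every $f$ in $P^j\cap xA=P^{j-r}(P^r\cap xA)$.

By $(d)$, the element $f=(u^{b'}H')(g_1,\ldots,g_m)$ of $P^j$ is divisible by $x$, already in $\mathbb Z[x,y,z,u]$. But
\[
t^{c'}\theta(f)=t^{c'}\varphi(u)^{b'}\varepsilon^jH'(G)
\]
is nonzero for large $\nu$. Thus $s(xA,A;\{P\})>r$.
\end{proof}

\section{Linear growth bounds the relation type}\label{growth}

Let $(A,\fm,k)$ be local, and let $I\subseteq\fm$ be generated by $C\geq2$ elements. The module $\mathcal R(I;M)$ defines a coherent sheaf $\cE$ on $\mathbb P_A^{C-1}$. Put $\Gamma_n(I;M)=H^0(\cE(n))$. This module does not depend on the generators, and it equals $I^nM$ for large $n$.

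We use the following form of Mumford's boundedness theorem \cite[Lecture 14]{mumford}, \cite[Theorem 5.3]{nitsure}: over any field, the regularity of a coherent subsheaf of $\mathcal O_{\mathbb P^{C-1}}^{\,C}$ is bounded in terms of $C$ and of its Hilbert polynomial.

\begin{proposition}\label{lin}
For each $C\geq2$ there is an integer $\rho(C)$ with the following property. Let $A$, $I$ and $M$ be as above, and suppose that
\[
\mu(M)\leq C,\qquad I^CM\cap H^0_I(M)=0,\qquad \mu(\Gamma_n(I;M))\leq C(n+1)\ \text{ for all } n\geq C .
\]
Then $\rt(I;M)\leq\rho(C)$.
\end{proposition}

\begin{proof}
After a faithfully flat extension we may assume that $k$ is infinite. Write $\Gamma_n=\Gamma_n(I;M)$, $\cF=\cE\otimes_Ak$ and $\cT=\operatorname{Tor}_1^A(\cE,k)$. The Hilbert polynomial of $\cF$ equals $\mu(\Gamma_n)$ for large $n$. So it has the form $en+\chi$ with $0\leq e\leq C$, and the support $Z$ of $\cF$ has dimension at most one. The sheaf $\cT$ is also supported on $Z$.

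Choose two linear forms $T_1,T_2$ without a common zero on $Z$. They define a finite projection $\pi$ to $\mathbb P^1_k$, which preserves the cohomology of all twists of $\cF$ and $\cT$. Each of $\pi_*\cF$ and $\pi_*\cT$ is a direct sum of line bundles and a torsion sheaf.

The generic stalk of $\pi_*\cF$ has dimension $e$ over $k(\mathbb P^1)$. Consider its subspaces spanned by $T_1^{-n}(I^nM\otimes k)$, for $n\geq0$. They increase strictly until they fill the stalk. So $(\pi_*\cF)(e)$ is generically generated by global sections, and $H^1(\cF(n))=0$ for $n\geq C$.

By the theorem on formal functions, $H^i$ vanishes for $i\geq2$ on coherent sheaves with support in that of $\cE$. Hence $H^1(\cE(n))\otimes k=H^1(\cF(n))$, and Nakayama's lemma gives
\begin{equation}\label{van}
H^i(\cE(n))=0\qquad\text{for } i\geq1 \text{ and } n\geq C .
\end{equation}
For $n\geq C$, the projection formula now reads $\Gamma_n\otimes^{\mathbf L}_Ak=\mathbf R\Gamma(\cE(n)\otimes^{\mathbf L}_Ak)$. As $\dim Z\leq1$, the hypercohomology spectral sequence gives an exact sequence
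\begin{equation}\label{ses}
0\longrightarrow H^1(\cT(n))\longrightarrow\Gamma_n\otimes k\longrightarrow H^0(\cF(n))\longrightarrow0 .
\end{equation}

Take $n=C$ in \eqref{ses}. Both $h^1(\cT(C))$ and $h^0(\cF(C))$ are then at most $C(C+1)$. For a sheaf on $\mathbb P^1$, the dimension of $H^1$ decreases strictly under twisting until it vanishes. Therefore $H^1(\cT(n))=0$ for $n\geq C(C+2)$.

The Hilbert polynomial of $\c F$ is $e(n-C)+h^0(\cF(C))$, so it belongs to a finite set that depends only on $C$. Also $\cF$ is a quotient of $\mathcal O^{\,C}$. By Mumford's theorem applied to the kernel, $I^nM\to H^0(\cF(n))$ is surjective for $n$ beyond a bound that depends only on $C$. By \eqref{ses} and Nakayama's lemma, $I^nM\to\Gamma_n$ is surjective beyond such a bound too.

The kernel of $I^nM\to\Gamma_n$ is $I^nM\cap H^0_I(M)$, which vanishes for $n\geq C$. Together with \eqref{van}, this bounds the regularity of $\mathcal R(I;M)$ in terms of $C$. Apply \eqref{reg}.
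\end{proof}

\section{Primes of two-dimensional rings have bounded relation type}\label{two}

We first show that primes of height one are uniformly close to principal ideals. We use the local Bertini theorem of Flenner \cite[Satz 2.1]{flenner} and Trivedi \cite{trivedi}: in a local ring, given finitely many nonmaximal primes, there is an element of the maximal ideal that avoids them and that lies in $\fp^{(2)}$ for no nonmaximal prime $\fp$.

\begin{lemma}\label{link}
Let $B$ be an excellent domain of dimension two. There is a constant $C$ such that the following holds for all but finitely many primes $P$ of height one. For every maximal ideal $\fm\supsetneq P$, there are nonzero elements $f\in PB_\fm$ and $c\in B_\fm$ with
\[
cP\subseteq fB_\fm\qquad\text{and}\qquad\omega(B_\fm/cB_\fm)\leq C .
\]
\end{lemma}

\begin{proof}
The normalization $\widetilde B$ is finite over $B$ and has finitely many singular points. Fix $y_0\neq0$ with $y_0\widetilde B\subseteq B$, and discard the primes of height one that contain $y_0$.

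Suppose first that $\widetilde B_\fm$ is regular. Being semilocal, it is factorial. So its unique prime over $P$ is principal, say generated by $g$. Then $f=y_0g$ lies in $PB_\fm$, and
\[
y_0^2P\subseteq f\,y_0\widetilde B_\fm\subseteq fB_\fm .
\]
We take $c=y_0^2$. Lemma~\ref{omega}(2) bounds $\omega(B_\fm/cB_\fm)$ independently of $\fm$.

Only finitely many $\fm$ remain, so we may assume that $(B,\fm)$ is local of dimension two. Apply the Bertini theorem to the singular primes of height one. We get $x\in\fm$ such that $B/xB$ is generically reduced. Its nilradical thus has finite length. Let $B'=(B/xB)_{\rm red}$, with normalization $O$, a finite $B'$-algebra and a principal ideal ring. Choose $y$ such that $(x,y)$ is $\fm$-primary, $y$ kills the nilradical of $B/xB$, and $yO\subseteq B'$. Put $\ell=\ell(B/(x,y))$, and discard the primes of height one that contain $x$.

Write $PO=gO$. Since $yg\in PB'$, we can lift it to some $f\in P$. Then $y^2PB'\subseteq fB'$, so $y^3P\subseteq fB+xB$. As $x\notin P$, we have $P\cap xB=xP$, and hence
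\[
y^3P\subseteq fB+xP .
\]
Moreover $P/xP$ is an ideal of $B/xB$, so $\mu(P)\leq\ell$ by Lemma~\ref{omega}(1). The determinant trick gives an element $c\equiv y^{3\ell}\pmod x$ that kills $P/fB$. In particular $c$ and $f$ are nonzero. Finally $\omega(B/cB)\leq\ell(B/(x,y^{3\ell}))\leq3\ell^2$.
\end{proof}

Let $X_\fm$ denote the punctured spectrum of $A_\fm$. We use the same symbol for a module and for its sheaf on $X_\fm$.

\begin{lemma}\label{sand}
Let $A$ be excellent of dimension at most two, and let $M$ be finitely generated. There is a constant $C$ such that the following holds for all but finitely many nonmaximal primes $P$. If $\fm\supset P$ is maximal and $n\geq0$, then every finitely generated $A_\fm$-submodule $N$ of $H^0(X_\fm,P^nM)$ that contains the image of $P^nM$ satisfies $\mu(N)\leq C(n+1)$.
\end{lemma}

\begin{proof}
Let $\fN$ be the nilradical of $A$. Refine the $\fN$-adic filtration of $M$ to a prime filtration $M=M_0\supset\cdots\supset M_l=0$, with
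\[
M_i/M_{i+1}\cong A/\fp_i,\qquad \fN^{d_i}M\supseteq M_i\supset M_{i+1}\supseteq\fN^{d_i+1}M .
\]
We discard finitely many primes: the minimal primes, the $\fp_i$, the primes of height one at which $A_{\rm red}$ is singular, and the exceptions of Lemma~\ref{link} for the two-dimensional domains $A/\fp_i$.

A remaining nonmaximal prime $P$ has height one, and $O=(A_{\rm red})_P$ is a discrete valuation ring. So $P$ contains a unique minimal prime $\fp$, and each $(M_i/M_{i+1})_P$ is either $0$ or $O$. Let $v\in P$ lift a uniformizer of $O$. Then $PA_P=(v)+\fN_P$, and
\begin{equation}\label{atP}
P^nM_P=\sum_{d\geq0}v^{\max(n-d,0)}\,\fN^dM_P .
\end{equation}
The modules $\fN^dM_P/\fN^{d+1}M_P$ are free over $O$. By induction on $d$, the intersection of \eqref{atP} with $\fN^dM_P$ is the sum of its terms of index at least $d$. Hence the image of $P^nM\cap M_i$ in $A/\fp_i$ agrees at $P$ with $P^j(A/\fp_i)$, where $j=\max(n-d_i,0)$. The two also agree at the other points of $X_\fm$, since $P$ is the unit ideal there. Note too that $P^jM_i\subseteq P^nM$.

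It follows that $N$ has a filtration with $l$ factors $N_i$ such that, for $B=(A/\fp_i)_\fm$, the module $N_i$ lies in $H^0(X_\fm,P^jB)$ and contains the image of $P^jB$. It is enough to bound each $\mu(N_i)$ linearly in $j$, with constants independent of $P$ and $\fm$.

If $\dim B\leq1$, then $N_i$ is isomorphic to an ideal of $B$, and Lemma~\ref{omega}(2) applies.

Suppose that $\dim B=2$. There are nonzero $f\in PB$ and $c\in B$ with $cP\subseteq fB$ and with $\omega(B/cB)$ uniformly bounded. If $\fp_i=\fp$, this is Lemma~\ref{link}. Otherwise take $c=f$ to be a fixed element of $\fp\setminus\fp_i$, and use Lemma~\ref{omega}(2). Since $H^0(X_\fm,B)$ lies in the normalization $\widetilde B$, we get
\[
c^jB\subseteq(c/f)^jN_i\subseteq\widetilde B .
\]
Therefore
\[
\mu(N_i)\leq1+\omega(\widetilde B/c^jB)\leq1+\omega(\widetilde B/B)+j\,\omega(B/cB).
\]
The term $\omega(\widetilde B/B)$ is bounded independently of $\fm$ by Lemma~\ref{omega}(2).
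\end{proof}

\begin{proposition}\label{dimtwo}
Let $A$ be excellent of dimension at most two, and let $M$ be finitely generated. Then $\rt(P;M)$ and $\mu(PA_\fm)$ are bounded, as $P$ runs over the primes and $\fm$ over the maximal ideals of $A$.
\end{proposition}

\begin{proof}
Finitely many primes may be ignored. Consider first the nonmaximal primes $P$ allowed by the proof of Lemma~\ref{sand}, for both $M$ and $A$, and let $\fm\supset P$ be maximal.

The module $H^0_\fm(A_\fm)$ vanishes unless $\fm$ is an associated prime, so its length is bounded. Lemma~\ref{sand} bounds the number of generators of the image of $PA_\fm$ in $H^0(X_\fm,P)$. Hence $\mu(PA_\fm)$ is bounded. Since $P$ is not associated to $M$ and has height one, and no embedded or minimal prime of dimension one contains it, we have $H^0_P(M_\fm)=H^0_\fm(M_\fm)$. This module has finite length and vanishes for almost all $\fm$. So $P^CM_\fm\cap H^0_P(M_\fm)=0$ for some uniform $C$.

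Put $\Gamma_n=\Gamma_n(PA_\fm;M_\fm)$, and let $n$ be such that $\fN^n=0$. The map $P^nM_\fm\to\Gamma_n$ is an isomorphism at the primes that do not contain $P$. It is also an isomorphism at $P$. Indeed, with $v$ as in \eqref{atP}, the blow-up of $PA_P$ consists of the single chart of $v$, the element $v$ is regular on $M_P$, and $P^{n+j}M_P=v^jP^nM_P$ for all $j\geq 0$.

The module $\Gamma_n$ has no $P$-torsion. It therefore embeds in $H^0(X_\fm,P^nM)$, and Lemma~\ref{sand} bounds $\mu(\Gamma_n)$ linearly in $n$. After enlarging $C$, the hypotheses of Proposition~\ref{lin} hold with one $C$ for all such $P$ and $\fm$. Hence $\rt(P;M)\leq\rho(C)$.

For the maximal ideals we use normal flatness, in the spirit of \cite{do}. By excellence, generic freeness and noetherian induction, $\Spec A$ is a finite union of sets $U$ of the following kind: $U$ is open in some $V(\fq)$ with $\fq$ prime, and over $U$ the ring $A/\fq$ is regular and $\gr_\fq(M)$ is flat over $A/\fq$. For a maximal ideal $\fm\in U$, put $d=\dim(A/\fq)_\fm$. Hironaka's isomorphism (\cite[Chapter II]{hironaka}; see \cite[Section 2]{djkn} for modules) reads
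\[
\gr_\fm(M)\cong\bigl(\gr_\fq(M)\otimes A/\fm\bigr)[T_1,\ldots,T_d].
\]
Thus $\rt(\fm;M)\leq\rt(\fq;M)$. Clearly also $\mu(\fm A_\fm)\leq\mu(\fq)+2$.
\end{proof}

\section{Final proofs}\label{final}

\begin{proof}[Proof of Theorem~\ref{A}]
If $\dim A\geq3$, Theorem~\ref{B} with $h=2$ gives primes with arbitrarily many generators. We recall the argument for the converse. If $\dim A\leq1$, there are only finitely many primes. If $\dim A=2$, take a system of parameters $x,y$. Only finitely many primes contain $x$. For any other prime $P$, the module $P/xP$ is an ideal of $A/xA$, so $\mu(P)\leq\ell(A/(x,y))$ by Lemma~\ref{omega}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Condition $(i)$ implies $(ii)$ on taking $M=A$, and it implies $(iii)$ by \eqref{srt}. Each of $(ii)$, $(iii)$ and $(iv)$ implies $(v)$ by Theorem~\ref{B}. Assume $(v)$. Proposition~\ref{dimtwo} gives $(i)$, together with a bound $C$ on the local numbers of generators of all primes. By Forster's theorem \cite{forster}, every prime is then generated by $C+2$ elements. This is $(iv)$.
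\end{proof}

\begin{remark}
The range of $h$ in Theorem~\ref{B} cannot be enlarged. In a regular local ring, the primes of height one are principal, and there is only one prime of height $\dim A$.
\end{remark}

\begin{remark}
Theorems~\ref{A} and~\ref{B} need no excellence, but Theorem~\ref{C} does. The last remark of \cite{pv} describes a one-dimensional noetherian domain with maximal ideals $\fm_g$, $g\geq1$, such that $\mu(\fm_gA_{\fm_g})=g+1$. That ring satisfies $(v)$ and not $(iv)$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{bs} M. Brodmann, R. Y. Sharp, \emph{Local cohomology}, Cambridge University Press, 1998.

\bibitem{cohen} I. S. Cohen, Commutative rings with restricted minimum condition, \emph{Duke Math. J.} 17 (1950).

\bibitem{djkn} A. De Stefani, J. Jeffries, N. KC, L. N\'u\~nez-Betancourt, Regularity is bounded on a quasi-excellent Noetherian scheme, arXiv:2606.11443.

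\bibitem{do} A. J. Duncan, L. O'Carroll, A full uniform Artin-Rees theorem, \emph{J. Reine Angew. Math.} 394 (1989).

\bibitem{eh} D. Eisenbud, M. Hochster, A Nullstellensatz with nilpotents and Zariski's main lemma on holomorphic functions, \emph{J. Algebra} 58 (1979).

\bibitem{flenner} H. Flenner, Die S\"atze von Bertini f\"ur lokale Ringe, \emph{Math. Ann.} 229 (1977).

\bibitem{forster} O. Forster, \"Uber die Anzahl der Erzeugenden eines Ideals in einem Noetherschen Ring, \emph{Math. Z.} 84 (1964).

\bibitem{gop1} S. Goto, L. O'Carroll, F. Planas-Vilanova, Sally's question and a conjecture of Shimoda, \emph{Nagoya Math. J.} 211 (2013).

\bibitem{gop2} S. Goto, L. O'Carroll, F. Planas-Vilanova, Noncomplete intersection prime ideals in dimension 3, \emph{Kyoto J. Math.} 55 (2015).

\bibitem{hironaka} H. Hironaka, Resolution of singularities of an algebraic variety over a field of characteristic zero, \emph{Ann. of Math.} 79 (1964).

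\bibitem{huneke} C. Huneke, Uniform bounds in noetherian rings, \emph{Invent. Math.} 107 (1992).

\bibitem{mmrs} L. Ma, P. M. McDonald, Rebecca R.G., K. Schwede, The Brian\c con-Skoda theorem for pseudo-rational and Du Bois singularities and uniformity in excellent rings, arXiv:2510.11540.

\bibitem{mac} F. S. Macaulay, \emph{The algebraic theory of modular systems}, Cambridge University Press, 1916.

\bibitem{moh} T. T. Moh, On the unboundedness of generators of prime ideals in power series rings of three variables, \emph{J. Math. Soc. Japan} 26 (1974).

\bibitem{mumford} D. Mumford, \emph{Lectures on curves on an algebraic surface}, Princeton University Press, 1966.

\bibitem{nitsure} N. Nitsure, Construction of Hilbert and Quot schemes, in \emph{Fundamental algebraic geometry}, American Mathematical Society, 2005.

\bibitem{oc} L. O'Carroll, A note on Artin-Rees numbers, \emph{Bull. London Math. Soc.} 23 (1991).

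\bibitem{op} L. O'Carroll, F. Planas-Vilanova, Irreducible affine space curves and the uniform Artin-Rees property on the prime spectrum, \emph{J. Algebra} 320 (2008).

\bibitem{pv} F. Planas-Vilanova, The strong uniform Artin-Rees property in codimension one, \emph{J. Reine Angew. Math.} 527 (2000); arXiv:math/9902106.

\bibitem{sally} J. D. Sally, \emph{Numbers of generators of ideals in local rings}, Marcel Dekker, 1978.

\bibitem{trivedi} V. Trivedi, A local Bertini theorem, \emph{Comm. Algebra} 22 (1994); erratum, 25 (1997).

\bibitem{wang} H.-J. Wang, Some uniform properties of 2-dimensional local rings, \emph{J. Algebra} 188 (1997).

\end{thebibliography}

\end{document}
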